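\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\disc}{\operatorname{disc}}
\newcommand{\herdisc}{\operatorname{herdisc}}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Cc}{\mathscr C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Discrepancy and Factorization without Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every set system, and more generally every integer matrix, has hereditary discrepancy at most $3\gamma_2^2$, where $\gamma_2$ is the factorization norm. The bound depends neither on the number of points nor on the number of sets, and the constant $3$ cannot be lowered below $2$. The bounds available so far were $O(\gamma_2\sqrt{\log m})$ for $m$ sets, and a bound $2^{O(\gamma_2^4)}$ that follows from the recent characterization of idempotent Schur multipliers. The new ingredient is that the Voronoi cell of a lattice is nearly invariant under small translations along short vectors of the dual lattice.

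We then take the degree into account. The largest hereditary discrepancy of a set system with $\gamma_2^2\leq k$ and degree at most $t$, where $k\le t$, has order $\min\{k,\sqrt{k\ln(et/k)}\}$. This is Spencer's bound, with $\gamma_2^2$ in place of the number of points and the degree in place of the number of sets.

As consequences, we characterize set-defined classes of graphs in terms of bounded noise, and we obtain $\varepsilon$-approximations of size $O(\gamma_2^2/\varepsilon)$ and an integrality gap $O(\gamma_2^2)$ for hitting sets. We also find the optimal lower bound on discrepancy in terms of degeneracy.
\end{abstract}

\section{Introduction and motivating problems}

Which set systems can be two-colored with an imbalance that does not grow with their size? The classical sufficient condition is sparsity: by the theorem of Beck and Fiala~\cite{BF}, it is enough that every point lies in few sets. Grobler, Jiang, Ossona de Mendez, Siebertz, and Vigny~\cite{GJOSV} carried this much further. They bounded the hereditary discrepancy of the neighborhoods of a $d$-degenerate graph by $3d$. They also obtained constant bounds for set-defined classes of graphs and for all set systems definable in classes with bounded expansion. Their method writes each set as a signed sum of boundedly many members of a system of bounded degree.

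All these systems have bounded factorization norm $\gamma_2$. This norm is the value of a semidefinite program, and it determines hereditary discrepancy up to factors logarithmic in the number $m$ of sets~\cite{MNT}. The upper bound $O(\gamma_2\sqrt{\log m})$, however, never certifies a constant discrepancy, and for real matrices its logarithm is necessary.

We show that the logarithm disappears for set systems once the norm is squared:
\[
\herdisc(\Ss)\leq 3\,\gamma_2(\Ss)^2 .
\]
Thus $\gamma_2^2$ does for an arbitrary set system what degeneracy does for a sparse graph. The proof uses no decomposition into sparse pieces. It uses the lattice generated by the vectors of an optimal factorization. Here are some problems that illustrate our results.

\begin{problem}\label{pb:group}
Let $A$ be a non-empty subset of a finite abelian group $\Gamma$, and assume that the absolute values of the Fourier coefficients of $1_A$ sum to at most $\gamma$. How many translates of $A$ are needed to cover $\Gamma$?
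\end{problem}
\begin{quote}
At most $(6\gamma^2+7)|\Gamma|/|A|$, with no logarithmic factor (Section~\ref{sec:group}).
\end{quote}

\begin{problem}\label{pb:eig}
Let $G$ be a graph whose least eigenvalue is $-\lambda$. Can its vertices be two-colored so that the imbalance of every neighborhood is bounded by a polynomial in $\lambda$?
\end{problem}
\begin{quote}
Yes: the imbalance can be made at most $12\lambda^2$ (Section~\ref{sec:eig}).
\end{quote}

\begin{problem}\label{pb:noise}
A subset $X$ of the vertices of a graph is secret. We want to publish all the numbers $|N(v)\cap X|$ after adding bounded noise, so that inserting or deleting one element of $X$ changes the law of the output by at most $1/2$ in total variation. For which classes of graphs is this possible?
\end{problem}
\begin{quote}
Exactly for the set-defined classes (Section~\ref{sec:noise}).
\end{quote}

Section~\ref{sec:prel} contains definitions, earlier work, and a summary of the results. Section~\ref{sec:bal} presents the balancing principle of Guo, Fang, and Lu in the form we need. We prove the main theorem in Section~\ref{sec:vor} and bring in the degree in Section~\ref{sec:deg}. Section~\ref{sec:conv} gives two converse statements, and Section~\ref{sec:app} gives applications.

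\section{Preliminaries and statement of the results}\label{sec:prel}

\subsection{Discrepancy}
For a real $m\times n$ matrix $M$, let
\[
\disc(M)=\min_{\varepsilon\in\{-1,1\}^n}\|M\varepsilon\|_\infty ,
\]
and let $\herdisc(M)$ be the largest discrepancy of a matrix formed by some of the columns of $M$. We identify a finite set system $(U,\Ss)$ with its incidence matrix, whose rows are the sets and whose columns are the points. Its \emph{degree} is the largest number of sets through a point. For a graph $G$, we write $\Ss^E(G)$ for the system of its neighborhoods and $\deg(G)$ for its degeneracy. The norm $\|\cdot\|$ is Euclidean.

Beck and Fiala~\cite{BF} bounded the discrepancy of a system of degree $t$ by $2t$. The bound $O(\sqrt t)$ that they conjectured was recently proved by Guo, Fang, and Lu~\cite{GFL}, together with the Koml\'os conjecture. We shall use the next two classical results. In the first, the upper bound is Spencer's and the lower bound comes from random set systems.

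\begin{theorem}[\cite{Spe}; see {\cite[Chapter 4]{Mat}}]\label{thm:spencer}
For integers $1\leq n\leq m$, the largest discrepancy of a system of at most $m$ sets on $n$ points is $\Theta\bigl(\min\{n,\sqrt{n\ln(em/n)}\}\bigr)$.
\end{theorem}

\begin{theorem}[Lov\'asz, Spencer, Vesztergombi~\cite{LSV}]\label{thm:lsv}
For every real $m\times n$ matrix $M$ and every $x\in\R^n$, there is a vector $z$ with $z_j\in\{\lfloor x_j\rfloor,\lceil x_j\rceil\}$ for all $j$ and $\|M(z-x)\|_\infty\leq\herdisc(M)$.
\end{theorem}

\subsection{The factorization norm}
The \emph{factorization norm} $\gamma_2(M)$ is the least $\gamma$ for which some Euclidean space contains vectors $a_1,\dots,a_m$ and $b_1,\dots,b_n$ with
\begin{equation}\label{eq:fact}
M_{ij}=\ip{a_i}{b_j},\qquad \|a_i\|\leq\gamma,\qquad \|b_j\|\leq 1 .
\end{equation}
It is a norm. It is invariant under transposition, and does not increase when rows or columns are deleted or repeated. It is submultiplicative for the entrywise product and multiplicative for the Kronecker product (see~\cite{MNT}). Identity matrices and all-ones matrices have norm~$1$. Taking a standard basis on one side shows that $\gamma_2(\Ss)^2$ is at most the degree of $\Ss$, and at most the largest size of a set in $\Ss$.

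In the following theorem, the upper bound is Larsen's application~\cite{Lar} of Banaszczyk's theorem~\cite{Ban}.

\begin{theorem}[Matou\v sek, Nikolov, Talwar~\cite{MNT}]\label{thm:mnt}
Every real matrix $M$ with $m\geq2$ rows satisfies
\[
\Omega\bigl(\gamma_2(M)/\log m\bigr)\leq\herdisc(M)\leq O\bigl(\gamma_2(M)\sqrt{\log m}\bigr).
\]
\end{theorem}

\subsection{Degenerate and set-defined classes}\label{sec:setdef}
Let $\gamma_2(G)$ denote the factorization norm of the adjacency matrix of a graph $G$. Orienting $G$ with out-degrees at most $\deg(G)$ writes this matrix as $N+N^{\mathsf T}$, where $N$ has at most $\deg(G)$ ones in each row. Hence
\begin{equation}\label{eq:degen}
\gamma_2(G)^2\leq 4\deg(G).
\end{equation}
For bipartite graphs without four-cycles, the two sides have the same order~\cite{BHT}. In general the left side can be far smaller.

A class of graphs is \emph{set-defined}~\cite{JNOS} if the vertices of its graphs can be labeled by tuples of a fixed length, so that adjacency is a fixed Boolean function of the equalities among the entries of the two labels. A \emph{blocky} matrix is a $0/1$ matrix whose ones form rectangles with pairwise disjoint row sets and pairwise disjoint column sets.

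\begin{theorem}[Beke, Goh, Hatami, Jaffe, Naylor~\cite{BGHJN}]\label{thm:blocky}
Every $0/1$ matrix $M$ with $\gamma_2(M)\leq\gamma$ is a signed sum of at most $2^{O(\gamma^4)}$ blocky matrices.
\end{theorem}

Consequently, a class is set-defined if and only if $\gamma_2$ is bounded on it (see also~\cite{ABHSZ}). Moreover, each row of a signed sum of $\ell$ blocky matrices is a signed sum of at most $\ell$ members of a set system of degree at most $\ell$. The Beck--Fiala theorem, applied as in~\cite{GJOSV}, therefore gives $\herdisc(M)\leq 2^{O(\gamma^4)}$. This is the best bound in terms of $\gamma_2$ alone that we know how to extract from the literature.

\subsection{Lattices}
Let $L\subseteq\R^d$ be a lattice of full rank. Its \emph{dual} $L^*$ consists of the vectors $b$ such that $\ip ab\in\Z$ for all $a\in L$. Its \emph{Voronoi cell} is the set of points for which $0$ is a nearest lattice point, that is,
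\[
V(L)=\bigl\{x\in\R^d:\ |\ip ax|\leq \|a\|^2/2\ \text{ for all }a\in L\bigr\}.
\]
It is a compact convex set, symmetric about the origin, and its translates by $L$ tile $\R^d$.

\subsection{Our results}
The main result is that $\herdisc(M)\leq3\gamma_2(M)^2$ for every integer matrix $M$ (Theorem~\ref{thm:main}). This replaces the exponential bound above by one that is optimal up to a factor $3/2$. It follows from a balancing theorem for lattices: vectors of $L^*$ of length at most $1$ can be signed so that their sum lies in $6V(L)$ (Theorem~\ref{thm:lattice}).

The passage from a nearly invariant density to a signing is due to Guo, Fang, and Lu~\cite{GFL}, who applied it to a product density on the cube. Our contribution is to find a suitable density for every integer matrix, namely the uniform density on a Voronoi cell (Lemma~\ref{lem:vor}).

We add a bound involving the degree (Theorem~\ref{thm:degree}). The two bounds together determine the worst hereditary discrepancy, up to a constant factor, for all values of the norm and the degree (Corollary~\ref{cor:extremal}). Up to constants, this one statement contains Spencer's theorem, the bound conjectured by Beck and Fiala, and the upper bound of Theorem~\ref{thm:mnt} for set systems.

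In the other direction, a nearly invariant distribution with bounded support forces $\gamma_2$ to be bounded (Theorem~\ref{thm:noise}). So does bounded discrepancy of all subgraphs of a graph (Theorem~\ref{thm:mono}); the latter result answers a question raised in~\cite[Section~3]{GJOSV}.

\section{Discrepancy and Nearly Invariant Densities}\label{sec:bal}

For a probability density $f$ on $\R^d$ and $u\in\R^d$, let
\[
\Delta_f(u)=\frac12\int|f(y)-f(y-u)|\,dy=1-\int\min\{f(y),f(y-u)\}\,dy .
\]
This is the total variation distance between $f$ and its translate by $u$.

The next lemma is a form of the balancing principle of Guo, Fang, and Lu~\cite{GFL}. They state it for densities that are nearly invariant in all directions, whereas we control only the directions of the given vectors. Karingula and Lovett~\cite{KL} gave such a version for finitely supported distributions, with a larger constant. We include a proof, which combines the lift and rearrangement of~\cite{GFL} with the induction of~\cite{KL}.

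\begin{lemma}\label{lem:bal}
Let $f$ be a bounded probability density on $\R^d$ with mean $\mu$, vanishing outside a compact convex set $K$. Let $v_1,\dots,v_n\in\R^d$ satisfy $\Delta_f(\tau v_j)\leq|\tau|/6$ for all $j$ and all $\tau\in\R$. Then $\mu+\sum_j\varepsilon_jv_j\in K$ for some $\varepsilon\in\{-1,1\}^n$.
\end{lemma}

\begin{proof}
We use induction on $n$, for all $d$ at once. If $n=0$, then $\mu\in K$ by convexity. Let $n\geq1$ and $v=v_n$. Define
\[
K'=\bigl\{(y,s'-s):\ -3\leq s\leq s'\leq3,\ \ y+sv\in K,\ \ y+s'v\in K\bigr\}\subseteq\R^{d+1}.
\]
This set is compact and convex, being a linear image of a compact convex set. A point $(y,\sigma)$ with $\sigma\geq0$ lies in $K'$ exactly when the interval $J_y=\{s\in[-3,3]:y+sv\in K\}$ is non-empty and has length at least $\sigma$.

For a bounded integrable function $g\geq0$ on $\R^d$ and for $\lambda>0$, let $m_g(y,\lambda)$ be the measure of $\{s\in[-3,3]:g(y+sv)>\lambda\}$. Put
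\[
Tg(y,\sigma)=\frac16\int_0^\infty \mathbf 1\bigl[0<\sigma<m_g(y,\lambda)\bigr]\,d\lambda .
\]
The operator $T$ is monotone and commutes with translations of $\R^d$. It satisfies
\[
\int Tg(y,\sigma)\,d\sigma=\frac16\int_{-3}^3g(y+sv)\,ds ,
\]
so it preserves integrals. Thus $Tf$ is a bounded probability density, and its mean has the form $(\mu,h)$. It vanishes outside $K'$, because $m_f(y,\lambda)$ is at most the length of $J_y$.

Given $u\in\R^d$, apply $T$ to $g=\min\{f,f(\cdot-u)\}$. The function $Tg$ has integral $1-\Delta_f(u)$, and it lies below both $Tf$ and the translate of $Tf$ by $(u,0)$. Hence
\begin{equation}\label{eq:contr}
\Delta_{Tf}\bigl((u,0)\bigr)\leq\Delta_f(u).
\end{equation}
For the last coordinate of the mean, Fubini's theorem gives
\begin{align*}
h&=\frac1{12}\int_{\R^d}\int_0^\infty m_f(y,\lambda)^2\,d\lambda\,dy\\
&=\frac1{12}\int_{-3}^3\int_{-3}^3\int_{\R^d}\min\{f(y+sv),f(y+s'v)\}\,dy\,ds\,ds'\\
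&\geq\frac1{12}\int_{-3}^3\int_{-3}^3\Bigl(1-\frac{|s-s'|}6\Bigr)\,ds\,ds'=\frac{36-12}{12}=2 .
\end{align*}

By~\eqref{eq:contr}, the induction hypothesis applies to $Tf$, to $K'$, and to the vectors $(v_j,0)$ with $j<n$. It gives signs such that $(y,h)\in K'$, where $y=\mu+\sum_{j<n}\varepsilon_jv_j$. So $J_y$ is a closed subinterval of $[-3,3]$ of length at least $2$. Such an interval contains $-1$ or $1$, and we take this value for $\varepsilon_n$.
\end{proof}

\section{Discrepancy and Voronoi Cells}\label{sec:vor}

This section proves the main theorem.

\begin{theorem}\label{thm:main}
For every integer matrix $M$ we have
\[
\herdisc(M)\leq3\,\gamma_2(M)^2 .
\]
\end{theorem}

\paragraph{About the exponent and the constant}
The system of all subsets of an $n$-element set has discrepancy $\lceil n/2\rceil$. Its matrix is the average of the all-ones matrix and of a sign matrix with $n$ columns, so its norm is at most $(\sqrt n+1)/2$. Hence the exponent $2$ is optimal, and the best constant lies between $2$ and $3$.

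\paragraph{About integrality}
The real matrix whose rows are all the vectors in $\{\pm1/\sqrt n\}^n$ has norm at most $1$ and discrepancy $\sqrt n$. So no bound in terms of $\gamma_2$ alone holds for real matrices.

\medskip
Integrality enters through the following lemma. Its bound does not depend on the dimension.

\begin{lemma}\label{lem:vor}
Let $L\subseteq\R^d$ be a lattice of full rank, and let $f$ be the uniform density on $V(L)$. Then, for every $b\in L^*$ and every $\tau\in\R$,
\[
\Delta_f(\tau b)\leq|\tau|\,\|b\|^2 .
\]
\end{lemma}

\begin{proof}
Replacing $b$ by $-b$ if needed, we may assume $\tau>0$. Let $X$ be uniform in $V(L)$, and let $P$ be the point of $L$ nearest to $X+\tau b$, which is almost surely unique. Then
\[
\Delta_f(\tau b)=\Pr[X+\tau b\notin V(L)]=\Pr[P\neq0].
\]

Translation by $\tau b$ preserves the uniform measure on the torus $\R^d/L$, and $V(L)$ is a fundamental domain. Therefore $X+\tau b-P$ is also uniform in $V(L)$. In particular it has the same mean as $X$, so that
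\begin{equation}\label{eq:mean}
\E P=\tau b .
\end{equation}

Suppose that $P\neq0$. Then $X+\tau b$ is strictly closer to $P$ than to $0$, while $X\in V(L)$. Thus
\[
\ip{P}{X+\tau b}>\|P\|^2/2\geq\ip PX ,
\]
which gives $\ip Pb>0$. As $b\in L^*$, the number $\ip Pb$ is an integer, so $\ip Pb\geq1$.

We have shown that $\mathbf 1[P\neq0]\leq\ip Pb$ almost surely. Taking expectations and using~\eqref{eq:mean}, we get $\Pr[P\neq0]\leq\tau\|b\|^2$.
\end{proof}

The uniformity of $X+\tau b-P$ is the basic fact behind dithered lattice quantization (see~\cite{ZF}). The integrality of $\ip Pb$ is what converts the identity~\eqref{eq:mean} into a bound on total variation.

\begin{theorem}\label{thm:lattice}
Let $L\subseteq\R^d$ be a lattice of full rank, and let $b_1,\dots,b_n\in L^*$ have length at most $1$. Then there are signs $\varepsilon_1,\dots,\varepsilon_n$ such that
\[
\Bigl|\Bigl\langle a,\sum_j\varepsilon_jb_j\Bigr\rangle\Bigr|\leq3\|a\|^2\qquad\text{for every }a\in L .
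\]
\end{theorem}

\begin{proof}
The uniform density on $V(L)$ has mean $0$. By Lemma~\ref{lem:vor}, it satisfies the hypothesis of Lemma~\ref{lem:bal} for the vectors $b_j/6$. Hence $\sum_j\varepsilon_jb_j\in6V(L)$ for some signs, which is the stated inequality.
\end{proof}

\begin{lemma}\label{lem:fact}
Let $M$ be a non-zero integer matrix and let $\gamma=\gamma_2(M)$. There are a full-rank lattice $L\subseteq\R^d$ and a factorization~\eqref{eq:fact} with all $a_i\in L$ and all $b_j\in L^*$.
\end{lemma}

\begin{proof}
Choose a factorization~\eqref{eq:fact} in $\R^d$ with $d$ minimal. Both families $(a_i)$ and $(b_j)$ span $\R^d$. Indeed, projecting all the vectors orthogonally onto the span of one family preserves the products $\ip{a_i}{b_j}$ and does not increase lengths.

Let $L$ be the additive group generated by the $a_i$. Since $M$ is integral, the injective linear map $a\mapsto(\ip a{b_j})_{j}$ sends $L$ into $\Z^n$. So $L$ is discrete. It is therefore a lattice of full rank, and every $b_j$ lies in $L^*$.
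\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Deleting columns does not increase $\gamma_2$, so it suffices to bound $\disc(M)$ for $M\neq0$. Take the factorization of Lemma~\ref{lem:fact} and the signs of Theorem~\ref{thm:lattice}. For every $i$,
\[
|(M\varepsilon)_i|=\Bigl|\Bigl\langle a_i,\sum_j\varepsilon_jb_j\Bigr\rangle\Bigr|\leq3\|a_i\|^2\leq3\gamma_2(M)^2 .\qedhere
\]
\end{proof}

\section{Discrepancy and Degree}\label{sec:deg}

When the degree is subexponential in $\gamma_2^2$, a better bound holds, and it does not need integrality.

\begin{theorem}\label{thm:degree}
Let $0<\gamma^2\leq t$. Let $M$ be a real matrix with $\gamma_2(M)\leq\gamma$, all of whose columns have squared length at most $t$. Then
\[
\herdisc(M)\leq16\,\gamma\sqrt{\ln(et/\gamma^2)} .
\]
\end{theorem}

Together with Theorem~\ref{thm:main}, this gives the right order in the whole range of parameters.

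\begin{corollary}\label{cor:extremal}
For integers $1\leq k\leq t$, the largest hereditary discrepancy of a set system with $\gamma_2^2\leq k$ and degree at most $t$ is
\[
\Theta\Bigl(\min\bigl\{k,\ \sqrt{k\ln(et/k)}\bigr\}\Bigr).
\]
\end{corollary}

\begin{proof}
The upper bounds are Theorems~\ref{thm:main} and~\ref{thm:degree}. A system of at most $t$ sets on $k$ points has $\gamma_2^2\leq k$ and degree at most $t$, so Theorem~\ref{thm:spencer} gives the lower bound.
\end{proof}

For Theorem~\ref{thm:degree}, we cut off a Gaussian density smoothly at the boundary of a cube. We control its translates through Fisher information, following Smirnov and Vershynin~\cite{SV}; see also Smirnov's related work~\cite{Smi} on intersections of slabs.

\begin{lemma}\label{lem:gauss}
Let $\Sigma$ be a positive definite $m\times m$ matrix with diagonal entries at most $\sigma^2$, and let $r>0$. There is a bounded even probability density $f$, vanishing outside $[-2r,2r]^m$, such that for every $v\in\R^m$,
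\[
4\,\Delta_f(v)^2\leq v^{\mathsf T}\Sigma^{-1}v+\frac{\pi^2}{2r^2}\,e^{-r^2/(2\sigma^2)}\,\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Define
\[
w(u)=\begin{cases}1&\text{if }|u|\leq r,\\ \cos^2\bigl(\pi(|u|-r)/(2r)\bigr)&\text{if }r<|u|<2r,\\ 0&\text{if }|u|\geq2r.\end{cases}
\]
This function is even and log-concave, and its derivative is Lipschitz. On $(-2r,2r)$, write $w=e^{-\phi}$. Then $w\phi''$ equals $0$ for $|u|<r$, and equals $\pi^2/(2r^2)$ for $r<|u|<2r$.

Let $f(z)$ be proportional to $\exp(-z^{\mathsf T}\Sigma^{-1}z/2)\prod_iw(z_i)$, and let $Z$ have density $f$. In the open cube, write $f=e^{-\Phi}$. The directional derivative $\partial_vf$ is Lipschitz and compactly supported, so $\int\partial_v^2f=0$. Almost everywhere in the cube, we have $\partial_v^2f=f\cdot\bigl((\partial_v\Phi)^2-\partial_v^2\Phi\bigr)$, and $f\,\partial_v^2\Phi$ is bounded. Hence
\begin{equation}\label{eq:fisher}
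\E\bigl(\partial_v\Phi(Z)\bigr)^2=\E\,\partial_v^2\Phi(Z)=v^{\mathsf T}\Sigma^{-1}v+\sum_iv_i^2\,\E\phi''(Z_i).
\end{equation}

Fix $i$. A centered Gaussian vector $Y$ with covariance $\Sigma$ can be written as $Y=Y_ic+Y'$, where $c$ is a fixed vector and $Y'$ is a centered Gaussian vector independent of $Y_i$. So the density of $Z_i$ is proportional to $w(u)q(u)$, where
\[
q(u)=e^{-u^2/(2\Sigma_{ii})}\,p(u),\qquad p(u)=\E\prod_{k\neq i}w(uc_k+Y'_k).
\]
The function $p$ is even. It is log-concave, because marginals of log-concave functions are log-concave~\cite{Pre}. Thus $p$ is non-increasing on $[0,\infty)$, and $q(u+r)\leq e^{-r^2/(2\sigma^2)}q(u)$ for $u\geq0$. It follows that
\[
\E\phi''(Z_i)\leq\frac{\pi^2}{2r^2}\cdot\frac{\int_r^{2r}q}{\int_0^rq}\leq\frac{\pi^2}{2r^2}\,e^{-r^2/(2\sigma^2)} .
\]
Finally, $2\Delta_f(v)\leq\int|\partial_vf|=\E|\partial_v\Phi(Z)|$. The lemma follows from the Cauchy--Schwarz inequality and~\eqref{eq:fisher}.
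\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The hypotheses survive the deletion of columns, so it suffices to bound $\disc(M)$. Take a factorization~\eqref{eq:fact}, let $A$ be the matrix with rows $a_i$, and put $\Sigma=AA^{\mathsf T}+\gamma^2I$. The diagonal entries of $\Sigma$ are at most $2\gamma^2$. A column $v=Ab_j$ of $M$ satisfies $vv^{\mathsf T}\preceq AA^{\mathsf T}\preceq\Sigma$, hence $v^{\mathsf T}\Sigma^{-1}v\leq1$.

Apply Lemma~\ref{lem:gauss} with $\sigma^2=2\gamma^2$ and $r=2\gamma\sqrt{\ln(et/\gamma^2)}$. Since $r\geq2\gamma$, every column $v$ satisfies
\[
4\,\Delta_f(\tau v)^2\leq\tau^2\Bigl(1+\frac{\pi^2}{8\gamma^2}\cdot\frac{\gamma^2}{et}\cdot t\Bigr)\leq\frac32\,\tau^2 .
\]
In particular $\Delta_f(\tau v)\leq2|\tau|/3$. Lemma~\ref{lem:bal} applies to the columns of $M/4$ and to the cube $[-2r,2r]^m$. It gives $\disc(M)\leq8r$.
\end{proof}

\section{Two Converse Statements}\label{sec:conv}

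Theorem~\ref{thm:main} has no unconditional converse: the initial segments of $\{1,\dots,n\}$ have hereditary discrepancy $1$ and norm $\Theta(\log n)$~\cite{MNT}. We describe two settings in which a polynomial converse does hold.

\subsection{Bounded noise and set-defined classes}\label{sec:noise}
Say that a random vector $Z\in\R^m$ \emph{$\delta$-masks} a matrix $M$ if, for every column $v$ of $M$, the laws of $Z$ and $Z+v$ are at total variation distance at most $\delta$. Gaussian noise shaped by a factorization is a standard tool for this purpose in differential privacy (see~\cite{ENU}). It is unbounded, and its largest coordinate may grow with $m$.

\begin{theorem}\label{thm:noise}
Let $M$ be an integer matrix and let $0<\delta<1$.
\begin{enumerate}
\item Some random vector $Z$ with $\|Z\|_\infty\leq\gamma_2(M)^2/(2\delta)$ $\delta$-masks $M$.
\item If $Z$ $\delta$-masks $M$ and $\|Z\|_\infty\leq R$ almost surely, then $R\geq(1-\delta)\gamma_2(M)$.
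\end{enumerate}
\end{theorem}

\begin{proof}
(1) We may assume $M\neq0$. Take the lattice $L$ and the factorization of Lemma~\ref{lem:fact}, and let $A$ have rows $a_i$. Let $X$ be uniform in $V(L)$ and put $Z=AX/\delta$. Then $|Z_i|\leq\|a_i\|^2/(2\delta)$. For the column $v=Ab_j$, we have $Z+v=A(X+\delta b_j)/\delta$. By Lemma~\ref{lem:vor}, the laws of $X$ and $X+\delta b_j$ are at distance at most $\delta$, and so are their images.

(2) Let $\nu$ be the law of $Z$ and let $v_j$ be the $j$th column. The minimum of the laws of $Z$ and $Z+v_j$ is a measure of mass $q_j\geq1-\delta$. This measure and its translate by $-v_j$ are both at most $\nu$. So they have densities $g_j$ and $g'_j$ with respect to $\nu$, with values in $[0,1]$. Comparing their first moments gives
\[
q_jv_j=\int z\,\bigl(g_j(z)-g'_j(z)\bigr)\,d\nu(z).
\]
Thus $M_{ij}$ is the inner product in $L^2(\nu)$ of the functions $z\mapsto z_i$ and $(g_j-g'_j)/q_j$. Their norms are at most $R$ and $1/(1-\delta)$, respectively.
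\end{proof}

Combining this with the consequence of Theorem~\ref{thm:blocky} recalled in Section~\ref{sec:setdef} solves Problem~\ref{pb:noise}.

\begin{corollary}
A class $\Cc$ of graphs is set-defined if and only if there is a constant $R$ such that the adjacency matrix of every $G\in\Cc$ is $\frac12$-masked by a random vector with coordinates in $[-R,R]$.
\end{corollary}

\subsection{Subgraphs and degeneracy}
For a graph $G$, let $D(G)=\max_{H\subseteq G}\disc(\Ss^E(H))$. It is proved in~\cite[Theorem~3.1]{GJOSV} that $D(G)$ lies between $\Omega(\log\deg(G))$ and $3\deg(G)$, and the possibility of a polynomial lower bound is raised there. The counting argument of that paper gives such a bound when its binomial estimate is sharpened.

\begin{theorem}\label{thm:mono}
For every graph $G$, we have $D(G)\geq\sqrt{\deg(G)/32}-1/2$. Consequently, if $g=\max_{H\subseteq G}\gamma_2(H)$, then
\[
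\frac g{12}-\frac12\leq D(G)\leq3g^2 .
\]
\end{theorem}

\paragraph{About the lower bound}
The square root is optimal, since $D(K_n)=O(\sqrt n)$ by Theorem~\ref{thm:spencer}.

\begin{proof}
Let $d=\deg(G)$, which we may assume positive, and let $D=D(G)$. Take a maximum cut in a subgraph of minimum degree $d$. This gives a bipartite subgraph of minimum degree at least $d/2$, with parts $A$ and $B$ such that $|A|\geq|B|$. Form $H$ by keeping each of its edges independently with probability $1/2$.

Fix $\chi\colon B\to\{-1,1\}$. For a vertex $v\in A$ of degree $k$ in the bipartite subgraph, the sum of $\chi$ over $N_H(v)$ is a translate of a binomial variable with parameters $k$ and $1/2$. It takes each value with probability at most $1/\sqrt k\leq\sqrt{2/d}$. These sums are independent for distinct $v\in A$. For every $H$, some $\chi$ makes all of them at most $D$ in absolute value. The union bound gives
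\[
1\leq2^{|B|}\Bigl((2D+1)\sqrt{2/d}\Bigr)^{|A|} .
\]
Hence $(2D+1)\sqrt{2/d}\geq1/2$, which is the first claim. The second follows from~\eqref{eq:degen} and Theorem~\ref{thm:main}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Definable set systems}
For a structure $\mathbf M$ and a formula $\varphi(\bar x;\bar y)$, let $\Ss^\varphi(\mathbf M)$ consist of the sets $\{\bar u:\mathbf M\models\varphi(\bar u;\bar v)\}$, one for each tuple $\bar v$.

\begin{corollary}\label{cor:qf}
Let $\mathbf M$ be an expansion of a finite graph $G$ by unary predicates and unary functions, and let $\gamma=\max\{1,\gamma_2(G)\}$. If $\varphi(\bar x;\bar y)$ is a quantifier-free formula with $k$ atoms, then
\[
\herdisc(\Ss^\varphi(\mathbf M))\leq3(2\gamma+1)^{2k}.
\]
\end{corollary}

\begin{proof}
Consider the matrix of an atom, with rows indexed by the values of $\bar y$ and columns by the values of $\bar x$. If the atom involves only one of the two tuples, this matrix has norm at most $1$. Otherwise it is obtained from an identity matrix, or from the adjacency matrix of $G$, by deleting and repeating rows and columns. So an atom has norm at most $\gamma$, and its negation has norm at most $\gamma+1$.

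The matrix of $\varphi$ is a sum of entrywise products of these matrices, with one product for each satisfying truth assignment of the atoms. Its norm is therefore at most $(2\gamma+1)^k$, and Theorem~\ref{thm:main} applies.
\end{proof}

When $G$ has no edges, this recovers the theorem on pointer structures in~\cite[Theorem~5.1]{GJOSV}, with the explicit bound $3\cdot9^k$.

\begin{remark}
The exponential dependence on $k$ is unavoidable. Let $G$ have vertices $1,\dots,k$ and, for every $I\subseteq\{1,\dots,k\}$, two more vertices with neighborhood $I$. The adjacency matrix of $G^2$ contains the complement of $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)^{\otimes k}$. This complement is defined by $2k$ unary atoms, and its norm is at least $(2/\sqrt3)^k-1$. By Theorem~\ref{thm:mnt}, its hereditary discrepancy is exponential in $k$.

Ordering $1,\dots,k$ first shows that all weak coloring numbers of $G$ are at most $k+1$. So the upper bound for graph powers stated in~\cite[Theorem~4.1]{GJOSV}, which is quadratic in these numbers, cannot hold in that form. This does not contradict the qualitative results of that paper.
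\end{remark}

\subsection{Approximations and hitting sets}
An \emph{$\varepsilon$-approximation} of $(U,\Ss)$ is a non-empty set $A\subseteq U$ such that $|A\cap S|/|A|$ differs from $|S|/|U|$ by at most $\varepsilon$ for every $S\in\Ss$. We write $\tau(\Ss)$ for the least size of a set meeting all members of $\Ss$. We write $\tau^*(\Ss)$ for the least total weight of a non-negative weighting of $U$ that gives every member weight at least $1$.

\begin{corollary}\label{cor:hit}
Let $\Ss$ be a non-empty system of non-empty sets with $\gamma_2(\Ss)\leq\gamma$. Then
\[
\tau(\Ss)\leq(6\gamma^2+7)\,\tau^*(\Ss).
\]
Moreover, for $0<\varepsilon\leq1$, the system $\Ss$ has an $\varepsilon$-approximation of size at most $12(\gamma^2+1)/\varepsilon$.
\end{corollary}

\begin{proof}
Rescale a factorization so that $\|a_i\|\leq1$ and $\|b_j\|\leq\gamma$. The vectors $(a_i,0)$, $(0,1)$, and $(b_j,1)$ show that $\Ss\cup\{U\}$ has squared norm at most $\gamma^2+1$. Its hereditary discrepancy is thus at most $h=3(\gamma^2+1)$.

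Let $x$ be an optimal weighting, and round $(h+1)x$ by Theorem~\ref{thm:lsv}. The resulting non-negative integer vector gives every set weight at least $1$. Its total weight is at most $(h+1)\tau^*+h\leq(2h+1)\tau^*$. Its support is the required hitting set.

For the second claim, let $s=2h/\varepsilon+h$. If $s\geq|U|$, take $A=U$. Otherwise, round the constant vector with entries $s/|U|$. This gives a set $A$ such that $|A\cap S|$ is within $h$ of $s|S|/|U|$ for all $S\in\Ss\cup\{U\}$. Then $2h/\varepsilon\leq|A|\leq4h/\varepsilon$, and $|A\cap S|$ is within $2h\leq\varepsilon|A|$ of $|A||S|/|U|$.
\end{proof}

The bound on $\tau$ has the right order. Indeed, the $k$-element subsets of a $2k$-element set have $\gamma_2^2\leq k$, $\tau^*=2$, and $\tau=k+1$.

\subsection{Translates of a set of small spectral norm}\label{sec:group}
We solve Problem~\ref{pb:group}. Write $1_A=\sum_\xi c_\xi\,\xi$, where $\xi$ ranges over the characters of $\Gamma$ and $\sum_\xi|c_\xi|\leq\gamma$. The set system $\{g-A:g\in\Gamma\}$ has entries
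\[
1_A(g-x)=\operatorname{Re}\sum_\xi c_\xi\,\xi(g)\,\overline{\xi(x)} .
\]
The real part of the term indexed by $\xi$ is an inner product in $\R^2$ of vectors of lengths $|c_\xi|$ and $1$. So the system has norm at most $\gamma$, and hereditary discrepancy at most $3\gamma^2$. The constant weighting shows that $\tau^*\leq|\Gamma|/|A|$. By Corollary~\ref{cor:hit}, some set $T$ of size at most $(6\gamma^2+7)|\Gamma|/|A|$ meets every $g-A$. This means that $A+T=\Gamma$.

\subsection{Graphs with bounded least eigenvalue}\label{sec:eig}
We solve Problem~\ref{pb:eig}. If $N$ is the adjacency matrix of $G$, then $N+\lambda I$ is the Gram matrix of vectors of length $\sqrt\lambda$. Hence $\gamma_2(G)\leq\gamma_2(N+\lambda I)+\lambda\leq2\lambda$, and Theorem~\ref{thm:main} gives $\herdisc(\Ss^E(G))\leq12\lambda^2$.

\section{Concluding Remarks}

The bound of Theorem~\ref{thm:main} can be computed efficiently, but our proof does not find the coloring efficiently. A polynomial-time algorithm is known for the Koml\'os problem~\cite{GFL2}. Here there is the further difficulty that the convex body is the Voronoi cell of an arbitrary lattice.

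\begin{problem}
Given a set system $\Ss$, can a coloring of discrepancy $O(\gamma_2(\Ss)^2)$ be found in polynomial time?
\end{problem}

If Theorem~\ref{thm:blocky} held with a polynomial number of blocky matrices, then the Beck--Fiala theorem would give a polynomial version of Theorem~\ref{thm:main} for set systems. Our proof produces no such decomposition. It does show that discrepancy cannot be used to rule one out.

\begin{problem}
Is every $0/1$ matrix $M$ a signed sum of a number of blocky matrices that is polynomial in $\gamma_2(M)$?
\end{problem}

\end{document}
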